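\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem*{nrem}{\textbf{Notational Remark}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\K}{\mathbf{K}}

\begin{document}

\title{\bf Universality and phase transition of the largest singular values
for long products of random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the largest singular values of a product of $M$ independent
$N\times N$ random matrices when $M$ and $N$ grow together. The entries are
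only assumed to be independent and standardized, with bounded sixth moments.
For complex entries, and with a general covariance matrix at the input, we
find the limiting distribution of the largest singular value. It is an
explicit Fredholm determinant when $M/N$ has a positive limit. When $M/N$
tends to zero slowly enough it is the Tracy--Widom law or a Baik--Ben
Arous--P\'ech\'e law, and the transition occurs when an input eigenvalue is
$M$ times the average. For both real and complex entries we show that the top
$N^{1/100}$ singular values of the product behave jointly as in the Gaussian
case. This proves the soft edge part of the universality conjecture of
Akemann, Burda and Kieburg for matrices with independent entries.
\end{abstract}

\section{Introduction}

Let $X_1,\dots,X_M$ be independent $N\times N$ random matrices with
independent entries. The entries need not have the same law. We assume that
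each entry $x$ satisfies
\begin{equation}\label{eq:H}
 \E x=0,\qquad \E|x|^2=1,\qquad \E|x|^6\le\mu
\end{equation}
for a fixed constant $\mu$. In the \emph{real case} ($\beta=1$) all entries
are real. In the \emph{complex case} ($\beta=2$) they satisfy $\E x^2=0$. Let
$\Sigma$ be a deterministic non-negative matrix of trace $1$, with eigenvalues
$\omega_1\ge\omega_2\ge\cdots$. Set
\begin{equation}
 Y_j=\frac{X_j}{\sqrt N},\qquad
 S_n=Y_n\cdots Y_1\,\Sigma\,Y_1^*\cdots Y_n^*,\qquad t=\frac MN,
\end{equation}
and denote the eigenvalues of $S_M$ by $\lambda_1\ge\lambda_2\ge\cdots$. For
$M=1$ these are the eigenvalues of a sample covariance matrix with population
covariance $\Sigma$. In the null case $\Sigma=I/N$, the numbers $N\lambda_j$
are the squared singular values of $Y_M\cdots Y_1$.

Long products arise as transfer matrices, as linearizations of chaotic
dynamics, and as Jacobians of deep networks. Their local spectral statistics
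are governed by the ratio $t$ of depth to width. When $t$ is of order one, a
new family of laws appears, between those of random matrix theory and the
independent Gaussian fluctuations of Lyapunov exponents. The question we
consider is whether these laws depend on the distribution of the entries.

\subsection{Some known results for long products}

The following results concern the null case, with $M,N\to\infty$.

\begin{itemize}
\item \textbf{Gaussian factors} \cite{ABK1}, \cite{LWW}: For complex Gaussian
entries, $\log\lambda_1$ has Tracy--Widom fluctuations when $t\to0$ and
Gaussian fluctuations when $t\to\infty$. When $t\to\tau\in(0,\infty)$, the top
eigenvalues converge to a determinantal process which depends on $\tau$.
\item \textbf{Invariant factors} \cite{Ahn}: The same process is the limit for
a large class of complex factors whose law is invariant under right
multiplication by unitary matrices. See \cite{GS} for the global fluctuations
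of invariant products.
\item \textbf{Independent entries} \cite{HN}, \cite{HJ}: For a fixed vector
$v$, the norm $|Y_M\cdots Y_1v|$ is asymptotically log-normal when
$t\to\tau$. The global distribution of the singular values is also known to be
universal. Neither result determines the law of $\lambda_1$.
\end{itemize}

Akemann, Burda and Kieburg \cite{ABK2} conjectured, with numerical support,
that the local statistics found for Gaussian factors are universal. The proofs
for Gaussian and invariant factors rest on exact formulas which require unitary
invariance. To our knowledge the conjecture has remained open for independent
non-Gaussian entries, even for $\lambda_1$.

Our approach starts from the work of Baik, Ben Arous and P\'ech\'e \cite{BBP}
on the case $M=1$. They keep the population covariance arbitrary and write the
law of $\lambda_1$ as a Fredholm determinant with a double contour integral
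kernel, in which each population eigenvalue contributes one simple factor. We
regard the product of the first few matrices as an unknown population
covariance. A formula of the same type then shows that very little needs to be
known about it.

\subsection{Definitions of some distribution functions}

\subsubsection{Critical distributions}

For non-negative numbers $\ell_0,\ell_1,\ell_2,\dots$ with finite sum, set
\begin{equation}\label{eq:Pi}
 \Pi(z)=\exp(-\ell_0e^{-z})\prod_{j\ge1}(1-\ell_je^{-z}).
\end{equation}
For $t>0$ define the kernel
\begin{equation}\label{eq:K}
 \K_{t,\Pi}(x,y)=\frac1{(2\pi i)^2t}\int_\Gamma dz\int dw\;
 e^{\frac{w^2-z^2}{2t}+\frac{(z-q)x-(w-q)y}{t}}\,
 \frac{\Pi(w)}{\Pi(z)}\,\frac1{2\sinh\frac{w-z}2}.
\end{equation}
The contour $\Gamma$ comes from $-\infty-i\pi/2$, passes to the right of all
the points $\log\ell_j$, $j\ge1$, and returns to $-\infty+i\pi/2$. It stays in
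the region $|\Im z|\le\pi/2$, $\Re z<q$, and it ends in two horizontal
half-lines. The variable $w$ runs upward on a vertical line to the right of
$q$. Changing $q$ only conjugates the kernel.

\begin{definition}
For $\tau>0$ and $\omega^\infty_1\ge\omega^\infty_2\ge\cdots\ge0$ with sum at
most $1$, let $\Pi$ be given by \eqref{eq:Pi} with $\ell_j=\omega_j^\infty$
and $\ell_0=1-\sum_{j\ge1}\omega_j^\infty$. Set
\[
 L_\tau(x;\omega^\infty)=\det(1-\K_{\tau,\Pi})_{L^2((x,\infty))}.
\]
\end{definition}

\subsubsection{Airy-type distributions}

\begin{definition}
For $r\ge0$ and real $w_1,\dots,w_r$, let $F_r(x;w_1,\dots,w_r)$ be the
Fredholm determinant on $L^2((x,\infty))$ of the kernel
\begin{equation}\label{eq:Airy}
 \frac1{(2\pi i)^2}\int db\int da\;
 e^{\frac{a^3}3-\frac{b^3}3+(b-q_0)u-(a-q_0)v}
 \prod_{j=1}^r\frac{a+w_j}{b+w_j}\cdot\frac1{a-b}.
\end{equation}
Here $q_0=2+\max_j|w_j|$, with $q_0=2$ if $r=0$. The variable $a$ runs upward
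on $\Re a=q_0+1$. The variable $b$ runs from $\infty e^{-2\pi i/3}$ to
$\infty e^{2\pi i/3}$, to the right of the points $-w_j$ and in the region
$\Re b\le q_0-1$.
\end{definition}

The function $F_0$ is the GUE Tracy--Widom distribution. The identity
\[
 \frac1{a-b}\Bigl(\prod_{j=1}^r\frac{a+w_j}{b+w_j}-1\Bigr)
 =\sum_{k=1}^r\frac{\prod_{j<k}(a+w_j)}{\prod_{j\le k}(b+w_j)}
\]
writes \eqref{eq:Airy} as a rank $r$ perturbation of the Airy kernel, and shows
that $F_r$ is the function introduced in \cite[Section 1.4]{BBP}.

\subsection{Main results}

Throughout the paper $\delta=1/100$.

\begin{theo}\label{thm:main}
In the complex case, the following holds for every real $x$ as $N\to\infty$.
\begin{itemize}
\item[(a)] When $t\to\tau\in(0,\infty)$ and $\omega_j\to\omega_j^\infty$ for
each $j$,
\begin{equation}
 \Prob(\log\lambda_1\le x)\to L_\tau(x;\omega^\infty),
\end{equation}
and the limit is a distribution function.
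\item[(b)] When $t\to0$ with $t\ge N^{-\delta}$, and for fixed $r\ge0$ and
$w_1\le\dots\le w_r$,
\begin{equation}
 \omega_j=t\bigl(1-(2t)^{1/3}w_j\bigr)\quad(1\le j\le r),\qquad
 \sum_{j>r}\omega_j^2=o(t^2),
\end{equation}
we have
\begin{equation}
 \Prob\Bigl(\frac{\log\lambda_1-\log t-1}{2^{-1/3}t^{2/3}}\le x\Bigr)
 \to F_r(x;w_1,\dots,w_r).
\end{equation}
\end{itemize}
\end{theo}

The null case is $\omega^\infty=0$ in (a) and $r=0$ in (b). Neither the
centering nor the limit involves the law of the entries. Part (a) also shows
that $\Sigma$ is forgotten as soon as $\omega_1\to0$. In part (b) the critical
value of an eigenvalue of $\Sigma$ is $M/N$, which is $M$ times the average
eigenvalue.

The second theorem covers real entries and a growing number of eigenvalues.
Call $F:\mathbb R^m\to\mathbb R$ \emph{admissible} if it is $C^3$, and $F$ and
all its partial derivatives of order at most three are bounded by $1$. For a
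matrix $S$ with eigenvalues $\lambda_1(S)\ge\lambda_2(S)\ge\cdots\ge0$, write
\[
 F[S]=F\bigl(N^\delta\log\lambda_1(S),\dots,N^\delta\log\lambda_m(S)\bigr),
\]
with $F[S]=0$ if $\lambda_m(S)=0$.

\begin{theo}\label{thm:compare}
Let $\Sigma=I/N$, $N^{1-\delta}\le M\le N^{1+\delta}$ and $m\le N^\delta$, in
the real or the complex case. Let $S_M^G$ be the matrix $S_M$ built from
Gaussian entries with the same $\beta$. Then for every admissible $F$,
\begin{equation}
 \bigl|\E F[S_M]-\E F[S_M^G]\bigr|\le CN^{-\delta},
\end{equation}
where $C$ depends only on $\mu$.
\end{theo}

Thus the joint law of the top $N^\delta$ logarithmic singular values is
universal down to the scale $N^{-\delta}$. This includes the whole soft edge
process, and the local statistics around any index $j$ with
$1\ll j\ll N^{\delta}$. The conjecture of \cite{ABK2} also concerns indices
proportional to $N$, the hard edge, and correlated factors. We do not treat
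these. In the real case we prove universality but give no formula for the
limit. The exponent $1/100$ has not been optimized.

Several ingredients are borrowed. Iterating the Harish-Chandra--Itzykson--Zuber
integral is the standard way to solve Gaussian products; see \cite{KS}. The
density \eqref{eq:density} below is the known one for Brownian motion on
$GL_R(\mathbb C)$; see \cite{JO}. The kernel \eqref{eq:K} is a multiplicative
analogue of the one in \cite{Joh}. Infinite dimensional limits of such
diffusions from general initial data are studied in \cite{AM}. The diffusion
limit for the Gram matrix of finitely many vectors appears, for Gaussian
weights, in \cite{LNR}. The replacement of one factor at a time is Lindeberg's
method; see \cite{Cha}.

\bigskip

Section \ref{sec:basic} contains the Fredholm determinant formula and an
outline of the argument. The asymptotics of the determinant are in Section
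\ref{sec:asym}. Section \ref{sec:first} deals with the first factors of the
product and Section \ref{sec:replace} with the remaining ones. The theorems are
proved in Section \ref{sec:proofs}. Section \ref{sec:heur} gives a heuristic
explanation of the critical value.

\begin{nrem}
We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_2$ for the
Hilbert--Schmidt norm, $V$ for the Vandermonde determinant, and $e_j(S)$ for the
$j$th elementary symmetric function of the eigenvalues of $S$. A \emph{frame}
is an $N\times R$ matrix with orthonormal columns, real if $\beta=1$. The
constants $C,c>0$ may change from line to line, and $N$ is always large.
\end{nrem}

\section{Basic formulas}\label{sec:basic}

\subsection{Eigenvalue density; a Fredholm determinant}

Let $\mathbf b_s$ be an $R\times R$ matrix of independent real ($\beta=1$) or
complex ($\beta=2$) Brownian motions with $\E|(\mathbf b_s)_{ij}|^2=s/2$.
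Define $\g_s$ by the It\^o equation
\begin{equation}\label{eq:g}
 d\g_s=\Bigl(d\mathbf b_s-\frac R4\,ds\Bigr)\g_s,\qquad \g_0=I.
\end{equation}
The law of $\g_s$ is invariant under orthogonal, respectively unitary,
conjugation. Moreover $\g_{s+s'}$ has the law of a product of independent
copies of $\g_s$ and $\g_{s'}$.

We first record that the determinant is continuous in its parameters.

\begin{lemma}\label{lem:cont}
Let $\Pi_n,\Pi$ be of the form \eqref{eq:Pi}, with $\sum_{j\ge0}\ell_j$ bounded
uniformly in $n$. If $\Pi_n\to\Pi$ locally uniformly and $t_n\to t>0$, then
$\det(1-\K_{t_n,\Pi_n})\to\det(1-\K_{t,\Pi})$ on $L^2((x,\infty))$ for every
$x$. The limit is continuous in $x$.
\end{lemma}

\begin{proof}
Choose $q$ with $\sum_{j\ge0}\ell_j\le e^{q-1}/2$ for all the sequences
involved. Let $\Gamma$ be the boundary of the half-strip $\Re z\le q-1$,
$|\Im z|\le\pi/2$, and take $\Re w=q+1$. On the horizontal parts of $\Gamma$ the
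number $e^{-z}$ is purely imaginary, so $|\Pi_n(z)|\ge1$. On the vertical part
$|\Pi_n(z)|\ge1/2$. Also $|\Pi_n(w)|\le C$, and the hyperbolic sine is bounded
away from zero. The factor $e^{(w^2-z^2)/2t_n}$ has Gaussian decay on both
contours. Hence the kernels converge pointwise, and they are bounded by
$Ce^{-c(x'+y')}$ at points $x',y'\ge x$. By Hadamard's inequality, dominated
convergence applies to the Fredholm series. The same bound gives the continuity
in $x$.
\end{proof}

\begin{prop}\label{prop:fred}
Let $\beta=2$ and $D=\diag(\ell_1,\dots,\ell_R)\ge0$, $D\ne0$. Put
$\Pi(z)=\prod_{j=1}^R(1-\ell_je^{-z})$. Then for $t>0$,
\begin{equation}\label{eq:fred}
 \Prob\bigl(\log\lambda_1(\g_tD\g_t^*)\le x\bigr)
 =\det(1-\K_{t,\Pi})_{L^2((x,\infty))}.
\end{equation}
\end{prop}

\begin{proof}
The law of $\lambda_1(\g_tD\g_t^*)$ is weakly continuous in $D$. So by Lemma
\ref{lem:cont} we may assume that the $\ell_j$ are positive and distinct. Write
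$\alpha_j=\log\ell_j$.

Let $U$ be a frame and let $Y$ have Gaussian entries. The non-zero eigenvalues
of $YUDU^*Y^*$ are those of the sample covariance matrix of $N$ samples of $R$
variables with population covariance $D$. By \cite[Section 2.1]{BBP}, their
density is proportional to
$V(\lambda)\det(e^{-N\lambda_k/\ell_j})\prod_k\lambda_k^{N-R}$. In the variables
$y_k=\log\lambda_k$ it becomes
\begin{equation}\label{eq:density}
 \mathrm{const}\cdot\frac{V(e^{-y})}{V(e^{-\alpha})}\,
 \det\bigl(\psi(y_k-\alpha_j)\bigr)_{1\le j,k\le R},
\end{equation}
where $\psi$ is the density of $\log(\gamma_N/N)$ and $\gamma_N$ is a gamma
variable of shape $N$. Andr\'eief's identity shows that the constant does not
depend on $\alpha$. It also shows that after $n$ Gaussian factors the density is
again \eqref{eq:density}, with $\psi$ replaced by its $n$-fold convolution.

Keep $R$ fixed, take $n=\lfloor tN\rfloor$ and let $N\to\infty$. The
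convolution converges, together with its exponential moments, to the normal law
with mean $-t/2$ and variance $t$. On the other hand, Proposition
\ref{prop:replace} below, whose proof does not use the present one, shows that
the eigenvalues converge in law to those of $\g_tD\g_t^*$. The logarithms of the
latter therefore have the density \eqref{eq:density} with
$\psi(y)=(2\pi t)^{-1/2}e^{-(y+t/2)^2/2t}$.

Set $\psi_j(y)=\psi(y-\alpha_j)$. With $Z$ a standard normal variable, set
\[
 Q_j(u)=\prod_{k\ne j}\frac{1-\ell_ku}{1-\ell_k/\ell_j},\qquad
 \phi_j(y)=\E\,Q_j\bigl(e^{-(y+t/2+i\sqrt tZ)}\bigr).
\]
The functions $\phi_j$ lie in the span of $1,e^{-y},\dots,e^{-(R-1)y}$. If $Z'$
is an independent copy of $Z$, then $\E e^{c(Z'+iZ)}=1$ for all $c$. Hence
$\int\phi_j\psi_k=Q_j(1/\ell_k)=\delta_{jk}$. It follows that
\eqref{eq:density} is proportional to $\det(\phi_j(y_k))\det(\psi_j(y_k))$, and
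by Andr\'eief's identity the left side of \eqref{eq:fred} equals
\[
 \det\Bigl(\delta_{jk}-\int_x^\infty\phi_j\psi_k\Bigr)_{1\le j,k\le R}.
\]
This is the Fredholm determinant of the kernel $\sum_j\psi_j(x)\phi_j(y)$. Now
\[
 \phi_j(y)=\frac1{i\sqrt{2\pi t}}\int
 e^{(w-y-t/2)^2/2t}\,Q_j(e^{-w})\,dw,\qquad
 Q_j(e^{-w})=\frac{\Pi(w)}{\Pi'(\alpha_j)(1-e^{\alpha_j-w})},
\]
where the integral is over any vertical line. The sum over $j$ is a sum of
residues at the points $z=\alpha_j$, so that
\[
 \sum_j\psi_j(x)\phi_j(y)=\frac1{(2\pi i)^2t}\int_\Gamma dz\int dw\,
 \frac{e^{(w-y-t/2)^2/2t}}{e^{(z-x-t/2)^2/2t}}\,
 \frac{\Pi(w)}{\Pi(z)}\,\frac1{1-e^{z-w}}.
\]
Expanding the squares, we see that this is a conjugate of \eqref{eq:K}.
\end{proof}

\subsection{Outline of the analysis}

We cut the product after $M_0\approx N^{1-3\delta}$ factors. Since $M_0$ is
much smaller than $N$, the trace of $S_{M_0}$ is still close to $1$, and its
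eigenvalues are close in $\ell^2$ to those of $\Sigma$. Since $M_0$ is not too
small, all but $R\approx N^{7\delta}$ of these eigenvalues are negligible.

The remaining factors therefore act on a frame with only $R$ columns. A single
factor spreads any frame over all $N$ coordinates, and after that the fourth
moments of the entries no longer matter. This lets us replace the remaining
factors by $\g$.

We are left with \eqref{eq:fred}, in which $D$ is random and has an unknown
law. But $D$ enters only through $\Pi$, and the trace and the $\ell^2$ estimate
determine $\Pi$ on the contours with enough precision.

\section{Asymptotics of the Fredholm determinant}\label{sec:asym}

\begin{prop}\label{prop:asym}
Let $\beta=2$. Let $R$, $t$ and $\ell_1\ge\dots\ge\ell_R\ge0$ vary along a
sequence, put $\ell_j=0$ for $j>R$, and write
$\Lambda=\lambda_1(\g_tD\g_t^*)$.
\begin{itemize}
\item[(a)] If $t\to\tau\in(0,\infty)$, $\ell_j\to\omega_j^\infty$ for each $j$
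and $\sum_j\ell_j\to1$, then
$\Prob(\log\Lambda\le x)\to L_\tau(x;\omega^\infty)$.
\item[(b)] Let $t\to0$ and $\kappa=(2t)^{1/3}$. If
\[
 \ell_j=t\bigl(1-\kappa w_j+o(\kappa)\bigr)\quad(j\le r),\qquad
 \sum_{j>r}\ell_j^2=o(t^2),\qquad \sum_j\ell_j=1+o(t^{2/3}),
\]
then $\Prob(\log\Lambda\le\log t+1+tx/\kappa)\to F_r(x;w_1,\dots,w_r)$.
\end{itemize}
\end{prop}

\subsection{Proof of Proposition \ref{prop:asym} (a)}

Since the $\ell_j$ are ordered, $\sum_{j>J}\ell_j^2\le C/J$. So on compact sets
\[
 \prod_{j>J}(1-\ell_je^{-z})
 =\exp\Bigl(-e^{-z}\sum_{j>J}\ell_j+O(1/J)\Bigr)
\]
for large $J$. Hence $\Pi$ converges locally uniformly to the function in the
definition of $L_\tau$. Apply Proposition \ref{prop:fred} and Lemma
\ref{lem:cont}. \qed

\subsection{Proof of Proposition \ref{prop:asym} (b)}

Multiplying $D$ by $1+o(t^{2/3})$ preserves the hypotheses and changes
$\log\Lambda$ by $o(t/\kappa)$. We may thus assume that $\sum_{j>r}\ell_j=1$.
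Put $s_j=\ell_j/t$. In \eqref{eq:K} take $q=\log t+\kappa q_0$, and set
$z=\log t+\kappa b$, $w=\log t+\kappa a$. Then
\begin{equation}\label{eq:scaled}
\begin{split}
 &\frac t\kappa\,\K_{t,\Pi}\Bigl(\log t+1+\frac{tu}\kappa,\
 \log t+1+\frac{tv}\kappa\Bigr)\\
 &\qquad=\frac1{(2\pi i)^2}\int db\int da\,
 \frac{\Phi(\kappa a)}{\Phi(\kappa b)}\,
 \frac{\kappa\,e^{(b-q_0)u-(a-q_0)v}}{2\sinh(\kappa(a-b)/2)},
\end{split}
\end{equation}
where
\[
 \Phi(\xi)=\kappa^{-r}e^{(\xi^2/2-\xi+1)/t}\prod_j(1-s_je^{-\xi}).
\]
We have $\sum_{j>r}s_j=1/t$ and $\sum_{j>r}s_j^2\to0$. Therefore, uniformly for
$\Re\xi\ge-1$,
\begin{equation}\label{eq:Phi}
 \Phi(\xi)=(1+o(1))\,e^{f(\xi)/t}\prod_{j\le r}\frac{1-s_je^{-\xi}}\kappa,
 \qquad f(\xi)=\frac{\xi^2}2-\xi+1-e^{-\xi}.
\end{equation}
As $f(\xi)=\xi^3/6+O(\xi^4)$, it follows that
$\Phi(\kappa a)\to e^{a^3/3}\prod_{j\le r}(a+w_j)$ locally uniformly. So the
integrand of \eqref{eq:scaled} converges to that of \eqref{eq:Airy}. It remains
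to choose contours on which it is dominated.

\emph{The contour for $a$.} Take $\Re a=q_0+1$. For real $\xi_0>0$ and
$\theta$,
\[
 \Re f(\xi_0+i\theta)=f(\xi_0)-\frac{\theta^2}2+e^{-\xi_0}(1-\cos\theta)
 \le f(\xi_0)-(1-e^{-\xi_0})\frac{\theta^2}2 .
\]
Also $|1-s_je^{-\kappa a}|\le C\kappa(1+|a|)$ for $j\le r$. Hence
$|\Phi(\kappa a)|\le C(1+|a|)^re^{-(\Im a)^2/2}$ on this line.

\emph{The contour for $b$.} It has three parts. The first is the arc
$|b|=q_0-1$, $|\arg b|\le2\pi/3$. The real zeros of $\Phi(\kappa b)$ lie to its
left, and $1/\Phi(\kappa b)$ is bounded on it.

The second part consists of the segments $\kappa b=\rho e^{\pm2\pi i/3}$ with
$\kappa(q_0-1)\le\rho\le\pi/\sqrt3$. Here $\Re(\kappa b)\ge-1$ and $\rho\le2$,
so
\[
 -\Re f(\kappa b)=\sum_{n\ge3}\frac{\rho^n}{n!}\cos\frac{n\pi}3
 \le-\frac{\rho^3}6+\rho^3\sum_{n\ge5}\frac{2^{n-3}}{n!}\le-\frac{\rho^3}9 .
\]
Moreover $|1-s_je^{-\kappa b}|\ge c\kappa$ for $j\le r$. By \eqref{eq:Phi},
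$|\Phi(\kappa b)|^{-1}\le Ce^{-2|b|^3/9}$.

The third part consists of the half-lines $\kappa b=-\sigma\pm i\pi/2$ with
$\sigma\ge\pi/(2\sqrt3)$. Every factor $1-s_je^{-\kappa b}$ has modulus at
least $1$ there. Thus
\[
 |\Phi(\kappa b)|^{-1}\le
 \exp\Bigl(-\frac1t\Bigl(\frac{\sigma^2}2-\frac{\pi^2}8+\sigma+1\Bigr)\Bigr)
 \le e^{-\sigma/t}.
\]
Since $1/t$ is much larger than $1/\kappa$, this is at most $e^{-A|b|}$
eventually, for any fixed $A$.

On these contours
$|2\sinh(\kappa(a-b)/2)|\ge\kappa\Re(a-b)\ge2\kappa$. For $u,v$ bounded below,
the exponential factor in \eqref{eq:scaled} is at most $Ce^{-u-v+C|b|}$. Hence
\eqref{eq:scaled} converges pointwise to \eqref{eq:Airy} and is bounded by
$Ce^{-u-v}$. The Fredholm determinants converge by Hadamard's inequality, and
the limit is continuous in $x$. \qed

\section{The first factors}\label{sec:first}

From now on $\beta$ is $1$ or $2$. For a row $x$ of one of the $X_j$ and a
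deterministic matrix $T$, Rosenthal's inequality, applied to each column of
$T$, and Minkowski's inequality give
\begin{equation}\label{eq:ros}
 \E|xT|^6\le C\|T\|_2^6.
\end{equation}
We also use repeatedly that $\E\tr(Y_jSY_j^*)=\tr S$ for deterministic $S$.

\begin{lemma}\label{lem:first}
\begin{itemize}
\item[(i)] For all $n$ and $j$,
$\Prob\bigl(\lambda_j(S_n)>e^{-n(j-1)/2N}\bigr)\le1/j!$.
\item[(ii)] For $n\le N$,
$\E\sum_j(\lambda_j(S_n)-\omega_j)^2+\E(\tr S_n-1)^2\le Cn/N$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $Y$ be one of the factors and let $I,J,J'$ be index sets of size $j$.
The minors of $Y$ satisfy
$\E\det Y_{IJ}\overline{\det Y_{IJ'}}=\delta_{JJ'}\,j!/N^j$. By the
Cauchy--Binet formula,
\[
 \E e_j(S_n)=e_j(\Sigma)\prod_{k=0}^{j-1}\Bigl(1-\frac kN\Bigr)^n
 \le\frac1{j!}\,e^{-nj(j-1)/2N}.
\]
Since $\lambda_j(S_n)^j\le e_j(S_n)$, the claim follows from Markov's
inequality.

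(ii) Let $T_n=Y_n\cdots Y_1\Sigma^{1/2}$. The matrix $T_n^*T_n$ has the same
eigenvalues as $S_n$, and it is a martingale started at $\Sigma$. Its increment
is the average, over the $N$ rows $x$ of $X_{n+1}$, of the conditionally
independent centered matrices $T_n^*(x^*x-I)T_n$. By \eqref{eq:ros}, both the
Hilbert--Schmidt norm and the trace of the increment have conditional second
moment at most $C(\tr S_n)^2/N$. It follows first that
$\E(\tr S_n)^2\le(1+C/N)^n\le C$. Orthogonality of the increments then gives
\[
 \E\|T_n^*T_n-\Sigma\|_2^2+\E(\tr S_n-1)^2\le Cn/N.
\]
Now apply the Hoffman--Wielandt inequality.
\end{proof}

\section{Replacement of the remaining factors}\label{sec:replace}

\begin{prop}\label{prop:replace}
Let $R\le2N^{7\delta}$, $m\le\min(R,N^\delta)$ and $n\le N^{1+\delta}$. Let $U$
be a deterministic frame and $D\ge0$ a deterministic $R\times R$ diagonal
matrix. For every admissible $F$ on $\mathbb R^m$,
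\begin{equation}
 \Bigl|\E F\bigl[Y_n\cdots Y_1UDU^*Y_1^*\cdots Y_n^*\bigr]
 -\E F\bigl[\g_{n/N}D\g_{n/N}^*\bigr]\Bigr|\le CN^{-\delta},
\end{equation}
where $C$ depends only on $\mu$.
\end{prop}

The bound is uniform in $D$. This matters, because the eigenvalues of $D$ will
be spread over an exponentially large range. The proof occupies the next three
subsections.

\subsection{Moments of one step}

For a frame $U$ with rows $U_1,\dots,U_N$, let $\nu(U)=\sum_p|U_p|^4\le R$.

\begin{lemma}\label{lem:step}
Let $Y$ be one of the factors and $\Delta=U^*Y^*YU-I$. Let $H,H'$ be Hermitian
matrices, real if $\beta=1$, with $\|H\|_2,\|H'\|_2\le1$. Then $\E\Delta=0$,
and
\begin{equation}\label{eq:step}
 \E\|\Delta\|_2^3\le\frac{CR^3}{N^{3/2}},\qquad
 \Bigl|\E\tr(H\Delta)\tr(H'\Delta)-\frac2{\beta N}\tr HH'\Bigr|
 \le\frac{C\nu(U)}N .
\end{equation}
If $YU=U'(I+\Delta)^{1/2}$ is a polar decomposition, with $U'$ a frame, then
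\begin{equation}\label{eq:deloc}
 \E\nu(U')\le CR^2/N.
\end{equation}
The matrix $\Delta'=\g_{1/N}^*\g_{1/N}-I$ is also centered, and it satisfies
\eqref{eq:step} with $R^2/N$ in place of $\nu(U)$.
\end{lemma}

\begin{proof}
Each entry of $\Delta$ is an average of $N$ independent centered variables,
whose third absolute moments are bounded by \eqref{eq:ros}. So its third
absolute moment is $O(N^{-3/2})$, and the first bound follows. For a row $x$
and a Hermitian matrix $A$, real if $\beta=1$,
\[
 \operatorname{Var}(xAx^*)=\frac2\beta\tr A^2
 +\sum_p\Bigl(\E|x_p|^4-1-\frac2\beta\Bigr)A_{pp}^2 .
\]
For $A=UHU^*$ we have $\tr A^2=\tr H^2$ and $|A_{pp}|\le|U_p|^2$. Summing over
the rows and polarizing, we obtain the second bound.

When $\|\Delta\|\le1/2$ we have $|U'_p|^4\le4|(YU)_p|^4$. Hence
\[
 \E\nu(U')\le\frac{CR^2}N+R\,\Prob(\|\Delta\|>1/2)
 \le\frac{CR^2}N+\frac{CR^4}{N^{3/2}}\le\frac{CR^2}N.
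\]

Finally let $B_s=\g_s^*\g_s$. By It\^o's formula,
$dB_s=\g_s^*(d\mathbf b_s+d\mathbf b_s^*)\g_s$. So $B_s$ is a martingale, and
the covariation of $\tr HB_s$ and $\tr H'B_s$ is
$\frac2\beta\tr(HB_sH'B_s)\,ds$. The Burkholder--Davis--Gundy and Gronwall
inequalities give $\E\|B_s-I\|_2^4\le CR^4s^2$ for $s\le1/N$. This implies the
first bound for $\Delta'$. Since $\E B_s=I$, it also gives
$\E\tr(HB_sH'B_s)=\tr HH'+O(R^2/N)$, which implies the second.
\end{proof}

\subsection{Smooth test functions}

Let $k=\lceil N^{5\delta}\rceil$. For an $R\times R$ matrix $S$ with
non-negative eigenvalues, set $h_0=0$ and $h_j(S)=k^{-1}\log e_j(S^k)$. When
$\lambda_j(S)>0$,
\[
 0\le h_j(S)-\sum_{i\le j}\log\lambda_i(S)\le\frac{j\log R}k .
\]
Define $\widetilde F[S]$ in the same way as $F[S]$, with $h_j-h_{j-1}$ in place
of $\log\lambda_j$. Then
\begin{equation}\label{eq:smooth}
 |\widetilde F[S]-F[S]|\le\frac{m^2N^\delta\log R}k\le N^{-\delta}.
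\end{equation}

\begin{lemma}\label{lem:taylor}
Let $W\ge0$ be any $R\times R$ matrix. There are a linear form $\mathcal L$ and
a symmetric bilinear form $\mathcal Q$, with
$|\mathcal Q(H,H')|\le CN^{16\delta}\|H\|\|H'\|$, such that
\begin{equation}\label{eq:taylor}
 \bigl|\widetilde F[(I+\Delta)W]-\widetilde F[W]-\mathcal L(\Delta)
 -\mathcal Q(\Delta,\Delta)\bigr|\le CN^{24\delta}\|\Delta\|^3
\end{equation}
for all Hermitian $\Delta\ge-I$. The constant does not depend on $W$.
\end{lemma}

\begin{proof}
If $W$ has rank less than $m$, then $\widetilde F[(I+\Delta)W]=0$ for all
$\Delta$. Otherwise, for $j\le m$, consider the polynomial
\[
 p_j(\Delta)=e_j\bigl(((I+\Delta)W)^k\bigr)
 =\tr\bigl(\wedge^j(I+\Delta)\cdot\wedge^jW\bigr)^k
\]
on all complex matrices $\Delta$. It satisfies $p_j(0)>0$. We have
$\|\wedge^j(I+\Delta)-I\|\le(1+\|\Delta\|)^j-1$. Expand the $k$th power, and
bound each term by H\"older's inequality for Schatten norms. This gives
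\[
 |p_j(\Delta)-p_j(0)|\le\bigl((1+\|\Delta\|)^{jk}-1\bigr)p_j(0).
\]
Put $\rho=1/(3km)$. On the ball $\|\Delta\|\le\rho$ the right side is less than
$p_j(0)/2$. So $\log(p_j(\Delta)/p_j(0))$ is analytic there and bounded by $1$.
By Cauchy's estimates, its derivatives of order $d\le3$ are bounded by
$C\rho^{-d}$ on $\|\Delta\|\le\rho/2$.

By the chain rule, the derivatives of order $d$ of
$\widetilde F[(I+\Delta)W]$ in Hermitian directions are bounded on that ball by
$C(mN^\delta/\rho)^d\le CN^{8\delta d}$. Taylor's formula gives
\eqref{eq:taylor} for $\|\Delta\|\le\rho/2$. For $\|\Delta\|>\rho/2$ we have
$N^{8\delta}\|\Delta\|\ge c$, and each of the four terms on the left side of
\eqref{eq:taylor} is bounded by a constant times the right side.
\end{proof}

\subsection{Proof of Proposition \ref{prop:replace}}

Let $U^{(0)}=U$ and $D_0=D$. Define successively
\[
 Y_jU^{(j-1)}=U^{(j)}(I+\Delta_j)^{1/2},\qquad
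 D_j=(I+\Delta_j)^{1/2}D_{j-1}(I+\Delta_j)^{1/2},
\]
where the first equation is a polar decomposition. The matrix in the first term
of the proposition is $U^{(n)}D_nU^{(n)*}$, so it has the same non-zero
eigenvalues as $D_n$.

Set $\Psi_s(S)=\E\widetilde F[\g_sS\g_s^*]$. By invariance of $\g_s$ under
conjugation, $\Psi_s(S)$ depends only on the eigenvalues of $S$. Let $T$ be an
$R\times R$ matrix and $T^*T=I+\Delta$. The matrices $TST^*$ and
$S^{1/2}(I+\Delta)S^{1/2}$ have the same eigenvalues. Therefore
\begin{equation}\label{eq:commute}
 \Psi_s(TST^*)=\Psi_s\bigl(S^{1/2}(I+\Delta)S^{1/2}\bigr)
 =\E\widetilde F[(I+\Delta)W],\qquad W=S^{1/2}\g_s^*\g_sS^{1/2}.
\end{equation}
This identity moves the perturbation from the middle of the product to its end,
where Lemma \ref{lem:taylor} applies.

Condition on $Y_1,\dots,Y_{j-1}$, and take $S=D_{j-1}$ and $s=(n-j)/N$. With
$T=(I+\Delta_j)^{1/2}$, the left side of \eqref{eq:commute} is $\Psi_s(D_j)$.
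With $T$ an independent copy of $\g_{1/N}$, its expectation is
$\Psi_{s+1/N}(D_{j-1})$. The matrix $W$ is the same in both cases, and it is
conditionally independent of the perturbation.

Apply Lemma \ref{lem:taylor} in both cases. The linear terms have mean zero. To
compare the quadratic terms, expand the perturbation in an orthonormal basis of
the Hermitian matrices (real if $\beta=1$), which has at most $R^2$ elements.
Lemma \ref{lem:step} yields
\[
 \bigl|\E\Psi_s(D_j)-\E\Psi_{s+1/N}(D_{j-1})\bigr|
 \le\frac{CN^{24\delta}R^3}{N^{3/2}}
 +\frac{CN^{16\delta}R^4}N\Bigl(\E\nu(U^{(j-1)})+\frac{R^2}N\Bigr).
\]
Use $\nu(U^{(0)})\le R$ for $j=1$, and \eqref{eq:deloc} for $j\ge2$. Summing
over $j$, we obtain
\[
 \bigl|\E\widetilde F[D_n]-\Psi_{n/N}(D)\bigr|
 \le CN^{46\delta-1/2}+CN^{59\delta-1}\le CN^{-\delta}.
\]
Together with \eqref{eq:smooth}, this proves the proposition. \qed

\section{Proofs of Theorem \ref{thm:main} and Theorem \ref{thm:compare}}
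\label{sec:proofs}

In this section $R=\lceil N^{7\delta}\rceil$. For a given $n$ we write
\begin{equation}\label{eq:split}
 S_n=UDU^*+S^\perp,
\end{equation}
where $D=\diag(\ell_1,\dots,\ell_R)$ contains the top $R$ eigenvalues of $S_n$,
$U$ is a frame of corresponding eigenvectors, and $S^\perp\ge0$. By Lemma
\ref{lem:first} (i), with probability at least $1-1/R!$,
\begin{equation}\label{eq:tail}
 \tr S^\perp\le Ne^{-n(R-1)/2N}.
\end{equation}
Applying the factors $Y_{n+1},\dots,Y_M$ to the two terms of \eqref{eq:split}
gives a decomposition $S_M=\widehat S+\widehat S^\perp$. By Weyl's inequality,
\begin{equation}\label{eq:weyl}
 \lambda_j(\widehat S)\le\lambda_j\le\lambda_j(\widehat S)+\tr\widehat S^\perp,
 \qquad \E\bigl(\tr\widehat S^\perp\mid Y_1,\dots,Y_n\bigr)=\tr S^\perp .
\end{equation}

\subsection{Proof of Theorem \ref{thm:main}}

Take $n=M_0=\lceil N^{1-3\delta}\rceil$, and put $\ell_j=0$ for $j>R$. By
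\eqref{eq:tail}, Lemma \ref{lem:first} (ii) and Chebyshev's inequality, the
event
\begin{equation}\label{eq:good}
 \tr S^\perp\le e^{-N^{3\delta}},\qquad
 \Bigl(\sum_j(\ell_j-\omega_j)^2\Bigr)^{1/2}+\Bigl|\sum_j\ell_j-1\Bigr|
 \le N^{-7\delta/5}
\end{equation}
has probability tending to $1$. It suffices to prove the convergence
conditionally on $Y_1,\dots,Y_{M_0}$, along an arbitrary sequence of
realizations satisfying \eqref{eq:good}.

The remaining time is $t'=(M-M_0)/N=t(1+O(N^{-2\delta}))$. In case (a),
\eqref{eq:good} gives the hypotheses of Proposition \ref{prop:asym} (a) at time
$t'$. In case (b) we have $N^{-7\delta/5}=o(t^{4/3})$ and
$N^{-2\delta}=o(t^{2/3})$. So the hypotheses of Proposition \ref{prop:asym} (b)
hold at time $t'$, and replacing $t'$ by $t$ in its conclusion changes $x$ by
$o(1)$. Hence $\lambda_1(\g_{t'}D\g_{t'}^*)$ has the asserted limit law in both
cases.

Now apply Proposition \ref{prop:replace} with $m=1$ to smooth approximations of
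the indicator function of a half-line $(y,\infty)$. On the scale of
$\log\lambda_1$ these have width $O(N^{-\delta})$. This is $o(1)$ in case (a)
and $o(t^{2/3})$ in case (b). The limit laws are continuous, so
$\lambda_1(\widehat S)$ has the same limit. By \eqref{eq:weyl} and Markov's
inequality, $0\le\lambda_1-\lambda_1(\widehat S)\le e^{-N^{2\delta}}$ with
probability tending to $1$. The thresholds for $\lambda_1$ in the theorem are
at least $cN^{-\delta}$, so this error is negligible. This proves the
convergence in (a) and (b).

It remains to see that $\log\lambda_1$ is tight in case (a). It is tight from
above because $\E\tr S_M=1$. Write $\tr S_j=(1+\xi_j)\tr S_{j-1}$, with
$\xi_j=0$ if $S_{j-1}=0$. The $\xi_j$ are martingale differences, and
$\E|\xi_j|^3\le CN^{-3/2}$ by \eqref{eq:ros}. With probability tending to $1$,
all $|\xi_j|\le1/2$, and then $\log\tr S_M\ge\sum_j(\xi_j-\xi_j^2)$. The right
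side is bounded in $L^1$. On the other hand, Lemma \ref{lem:first} (i) shows
that $\sum_{j>J}\lambda_j\to0$ in probability as $J\to\infty$, uniformly in
$N$. Since $\lambda_1\ge(\tr S_M-\sum_{j>J}\lambda_j)/J$, tightness from below
follows. \qed

\subsection{Proof of Theorem \ref{thm:compare}}

We first show that
\begin{equation}\label{eq:lower}
 \Prob\bigl(\lambda_m<e^{-2N^{5\delta}}\bigr)\le CN^{-2\delta}.
\end{equation}
Start from a fixed frame with $m$ columns, and define the $m\times m$ matrices
$\Delta_1,\dots,\Delta_M$ as in the proof of Proposition \ref{prop:replace}.
Since $\Sigma=I/N$, Cauchy's interlacing theorem gives
\[
 \lambda_1\cdots\lambda_m\ge N^{-m}\prod_{j=1}^M\det(I+\Delta_j).
\]
By \eqref{eq:step}, all $\|\Delta_j\|\le1/2$ outside an event of probability
$CN^{4\delta-1/2}$, and in that case
$\log\det(I+\Delta_j)\ge\tr\Delta_j-\|\Delta_j\|_2^2$. Also by
\eqref{eq:step}, $\E\sum_j\|\Delta_j\|_2^2\le CN^{3\delta}$, and the martingale
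$\sum_j\tr\Delta_j$ has variance at most $CN^{4\delta}$. So the product of the
determinants exceeds $e^{-N^{5\delta}}$ outside an event of probability
$CN^{-2\delta}$. Finally, $\lambda_1\le N$ with probability at least $1-1/N$,
and then $\lambda_m\ge N^{-m}\lambda_1\cdots\lambda_m$. This proves
\eqref{eq:lower}.

Now take $n=\lfloor M/2\rfloor$ in \eqref{eq:split}. By \eqref{eq:tail} and
\eqref{eq:weyl}, $\tr\widehat S^\perp\le e^{-cN^{6\delta}}$ with probability at
least $1-C/N$. In view of \eqref{eq:lower}, outside an event of probability
$CN^{-2\delta}$ we have
$|\log\lambda_j-\log\lambda_j(\widehat S)|\le1/N$ for all $j\le m$. Applying
Proposition \ref{prop:replace} conditionally on $Y_1,\dots,Y_n$, we get
\[
 \E F[S_M]=\E F\bigl[\g_{(M-n)/N}D\g_{(M-n)/N}^*\bigr]+O(N^{-\delta}).
\]
The expectation on the right does not involve the law of $Y_{n+1},\dots,Y_M$.
So these factors may be replaced by Gaussian ones at a cost $O(N^{-\delta})$.

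The product and its adjoint have the same singular values, and the factors of
the adjoint also satisfy \eqref{eq:H}. Apply the same argument to the adjoint,
cut after its first $M-n$ factors. This replaces $Y_1,\dots,Y_n$ by Gaussian
factors as well, and completes the proof. \qed

\section{A heuristic argument for the critical value}\label{sec:heur}

This section is informal and is not used in the proofs. Suppose that $t$ is
small and that the trace of $\Sigma$ is spread over many small eigenvalues,
apart from one eigenvalue $\omega$. The small eigenvalues contribute
$\exp(-e^{-z})$ to $\Pi$. To leading order, the saddle point equation for
\eqref{eq:K} is then
\[
 x=z+te^{-z}.
\]
The right side has its minimum $\log t+1$ at $z=\log t$, so the edge of the
spectrum is at $et$. The remaining eigenvalue contributes a pole at
$z=\log\omega$. This pole lies to the right of the double saddle point exactly
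when $\omega>t$. In that case its residue produces an outlier near
$\omega e^{t/\omega}$.

As the depth increases, the outlier therefore follows the curve
$t\mapsto\omega e^{t/\omega}$, while the edge follows the line $t\mapsto et$.
The two are tangent at $t=\omega$. An eigenvalue of $\Sigma$ which is $K$ times
the average thus stays visible for about $K$ factors and then merges with the
edge. Theorem \ref{thm:main} (b) describes the fluctuations at that depth.

\end{document}
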